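\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LIP}{\operatorname{LIP}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cK}{\mathcal{K}}

\title{Nash embeddings of metric spaces with curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

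\begin{abstract}
The isometric embedding problem for length spaces asks which of them can be realized as subsets of a Euclidean space with the induced length metric. We solve it for proper spaces of finite Assouad dimension: an embedding exists if and only if, for every measure, the space has almost Euclidean coordinates along almost every curve. As a consequence every $\RCD(K,N)$-space embeds in $\R^q$, for any $q>2N$, with the lengths of all curves preserved. In particular $n$-dimensional Alexandrov spaces embed in $\R^{2n+1}$. The result also applies to spaces with curvature bounded above.

A dimension bound alone does not even give an embedding which preserves lengths up to a constant. We construct a compact geodesic space of Hausdorff dimension two which has no map of bounded length distortion into Hilbert space. This disproves a conjecture of Le Donne.
\end{abstract}

\maketitle

\section{Introduction}

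Length spaces with curvature bounds arise as limits, quotients and gluings of Riemannian manifolds, and a large part of Riemannian geometry has by now been extended to them. For Alexandrov spaces, $\CAT(\kappa)$-spaces and $\RCD$-spaces this includes a first order calculus in which the gradient comes from a scalar product, see e.g. \cite{AGS14,DGPS,KMS}.

The \emph{isometric embedding problem} asks whether such a scalar product can be induced from an ambient Euclidean space. To state it, call a continuous map $F\colon X\to\R^q$ on a length space $X$ a \emph{path isometry} if
\begin{equation}\label{eq:path-isometry}
\len(F\circ\gamma)=\len(\gamma)\quad\text{for every curve }\gamma\text{ in }X,
\end{equation}
rectifiable or not. The problem is to decide which spaces admit a path isometry that is also a topological embedding. In that case $X$ is isometric to $F(X)$ with the induced length metric.

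Riemannian manifolds admit such embeddings by the theorem of Nash \cite{Nash54}, and path isometries without codimension by Gromov \cite{Gro}. Non-Euclidean normed planes admit no path isometries, by Rademacher's theorem. Among singular spaces, Euclidean polyhedra were treated by Zalgaller, Burago--Zalgaller, Krat, Akopyan and Minemyer \cite{Zal,BZ,Krat,Ako,Min}. Petrunin \cite{Pet} showed that a compact space has an intrinsic isometry into $\R^n$, a somewhat stronger notion, exactly when it is an inverse limit of Euclidean polyhedra of dimension at most $n$. Le Donne \cite{LD} embedded sub-Riemannian manifolds. The last two results start from an approximation of the space from below by polyhedra or manifolds, and a curvature bound does not come with such an approximation. For compact $\RCD(K,N)$-spaces the heat kernel gives embeddings into $L^2$ which are asymptotically isometric in an integral sense \cite{AHPT}, while exact isometric immersions by eigenfunctions are very restrictive \cite{Hon}. To our knowledge, the existence of an embedding satisfying \eqref{eq:path-isometry} has been open for Alexandrov spaces, Ricci limit spaces and $\CAT(\kappa)$-spaces. We prove it in all of these cases, in finite dimensions.

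\subsection{Embedding curvewise Euclidean spaces}

Although the problem involves no measure, our criterion is stated in terms of all measures on the space. The notation is explained in Section \ref{subsec:notation}.

\begin{defn}\label{def:curvewise}
A proper metric space $X$ is \emph{curvewise Euclidean} if the following holds for every measure $\mu$ on $X$ and every $\eps\in(0,1)$. Up to a $\mu$-null set, $X$ is covered by countably many Borel sets $S$, each admitting a Lipschitz map $u\colon X\to\ell^2$ such that $\Lip_au\le1$ on $S$ and, for almost every curve $\gamma$,
\[
|(u\circ\gamma)'_t|\ge(1-\eps)|\gamma'_t|\quad\text{for a.e. }t\in\gamma^{-1}(S).
\]
\end{defn}

\begin{thm}\label{thm:main}
Let $X$ be a proper length space whose compact subsets have Assouad dimension at most $s<\infty$, and let $q>2s$ be an integer. The following are equivalent.
\begin{enumerate}
\item $X$ is curvewise Euclidean.
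\item Every map $F_0\colon X\to\R^q$ with $\LIP(F_0)<1$ is a uniform limit of injective path isometries.
\item There is a path isometry $X\to\R^q$ which is a homeomorphism onto a closed set.
\end{enumerate}
\end{thm}

\begin{remark}
Condition (1) is trivially satisfied if some map $X\to\ell^2$ preserves the lengths of rectifiable curves. For $X$ as above, the existence of such a map therefore implies (3).
\end{remark}

The main application is to spaces with curvature bounds.

\begin{cor}\label{cor:curvature}
Conditions (1)--(3) hold in each of the following cases.
\begin{enumerate}
\item[(a)] $X$ is an $\RCD(K,N)$-space with $N<\infty$, and $q>2N$.
\item[(b)] $X$ is a complete $n$-dimensional Alexandrov space with curvature bounded below, or a pointed Gromov--Hausdorff limit of complete $n$-manifolds with a uniform lower Ricci bound, and $q\ge2n+1$.
\item[(c)] $X$ is a proper, locally $\CAT(\kappa)$ length space whose compact subsets have Assouad dimension at most $s$, and $q>2s$.
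\end{enumerate}
\end{cor}

Our method comes from the work of Eriksson-Bique, Rajala and Soultanis \cite{ERS} on the tensorization of Sobolev spaces. They compare curves through a common point to get a sharp inequality for asymptotic Lipschitz constants, and transfer it to weak gradients by density in energy. They then use finite dimensionality to replace the gradient by a quadratic form. We apply this scheme to \emph{every} measure on $X$. Domination by a quadratic form is a convex condition, so the Hahn--Banach theorem turns estimates valid almost everywhere for each measure into an estimate valid at every point (Proposition \ref{prop:everywhere}).

This principle is used twice. First it factors Lipschitz maps on $X$, approximately, through a Euclidean space of uncontrolled dimension. Then it lowers the dimension, with an arbitrarily small loss in the Lipschitz constant, until the factorization passes through a polyhedron of dimension at most $2s$. From there the proof follows known lines: we fold the polyhedron as in \cite{Pet}, and use Baire's theorem as in \cite{KSS,LD}.

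\subsection{Maps of bounded length distortion}

A continuous map $F$ has \emph{bounded length distortion} if, for some $C\ge1$ and all curves $\gamma$,
\begin{equation}\label{eq:bld}
C^{-1}\len(\gamma)\le\len(F\circ\gamma)\le C\len(\gamma).
\end{equation}
Normed planes are no obstruction to \eqref{eq:bld}. Le Donne \cite{LD} showed that compact spaces of finite Hausdorff dimension have Lipschitz embeddings into Euclidean spaces, and conjectured that for length spaces the embedding can be chosen with bounded length distortion. Such spaces are infinitesimally quasi-Hilbertian for every measure \cite{ERS}, so one might expect a version of Theorem \ref{thm:main} with constants to prove this. However, the conjecture is false.

\begin{thm}\label{thm:bld}
There is a compact geodesic space $X$ with $0<\mathcal H^2(X)<\infty$ such that no map from $X$ to a Hilbert space satisfies \eqref{eq:bld} for all rectifiable curves.
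\end{thm}

We do not claim that the dimensions in Corollary \ref{cor:curvature} are optimal. If injectivity is dropped, our proof gives path isometries into $\R^{2\lfloor s\rfloor}$, which leaves the following question open.

\begin{question}
Does every $n$-dimensional Alexandrov space admit a path isometry into $\R^n$?
\end{question}

\subsection{Notation and conventions}\label{subsec:notation}

The space $X=(X,d)$ is always proper, and $\rho_z=d(z,\cdot)$. We write $\LIP(f)$ for the Lipschitz constant of $f$ and
\[
\Lip_af(x)=\lim_{r\to0}\LIP(f|_{B(x,r)})
\]
for its asymptotic Lipschitz constant, which is upper semicontinuous. In a length space $\LIP(f)=\sup\Lip_af$. Euclidean and Hilbert norms are denoted by $|\cdot|$. For Lipschitz $g\colon X\to\R^m$ and $x\in X$, Dini's theorem gives
\begin{equation}\label{eq:dini}
\LIP(\xi\cdot g|_{B(x,r)})\searrow\Lip_a(\xi\cdot g)(x)\quad\text{as }r\to0,\text{ uniformly in }|\xi|=1.
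\end{equation}
The Assouad dimension of a space is the infimum of those $t$ for which, for some $C$ and all $r<R$, every $R$-ball is covered by $C(R/r)^t$ balls of radius $r$. If a compact set $Z$ has Assouad dimension at most $s$, then $\dim_HZ\le s$ and $\dim_H(Z\times Z)\le2s$.

Except for the reference measure of an $\RCD$-space, a \emph{measure} is a finite Borel measure with compact support. Given a measure $\mu$, the phrase ``almost every curve'' refers to the $2$-modulus on non-constant absolutely continuous curves. The minimal $2$-weak upper gradient of $f$ is $|Df|$, and $W^{1,2}$ is the associated Sobolev space, see \cite{HKST}. We use four known results, the last three under the assumption $\dim_H\spt\mu<\infty$.

\begin{enumerate}
\item[(S1)] \emph{Density in energy} \cite{AGS13,ACD}. For every Lipschitz function $f$ there are Lipschitz functions $f_j$ with $f_j\to f$ and $\Lip_af_j\to|Df|$ in $L^2(\mu)$.

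\item[(S2)] \emph{Charts} \cite{ES}. Up to a null set, $X$ is covered by countably many $2$-weak charts $(U,\varphi)$, where $U$ is Borel, $\varphi\colon X\to\R^k$ is Lipschitz and $0\le k\le\dim_H\spt\mu$. On a chart, each Lipschitz function $f$ has an a.e. unique Borel differential $\ud_xf\in(\R^k)^*$ such that, for almost every curve $\gamma$,
\[
(f\circ\gamma)'_t=\ud_{\gamma_t}f\big((\varphi\circ\gamma)'_t\big)\quad\text{for a.e. }t\in\gamma^{-1}(U).
\]
There are norms $|\cdot|_x$ on $(\R^k)^*$ with $|Df|(x)=|\ud_xf|_x$ a.e. in $U$. We denote the dual norms on $\R^k$ by $\|\cdot\|_x$. The differential is linear and local in $f$. Charts and differentials are unaffected by a bi-Lipschitz change of metric.

\item[(S3)] \emph{Curves through a point} \cite[Theorem 1.1]{ES}. Let $\mathcal G$ be a Borel set of pairs $(\gamma,t)$ with $|\gamma'_t|>0$ which, for almost every $\gamma$, contains a.e. such pair. If $f$ is Lipschitz then, for a.e. $x$ with $|Df|(x)>0$,
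\[
|Df|(x)\le\sup\big\{|(f\circ\gamma)'_t|/|\gamma'_t|:(\gamma,t)\in\mathcal G,\ \gamma_t=x\big\},
\]
the supremum being taken over pairs where the derivative exists.

\item[(S4)] \emph{Quasi-Hilbertianity} \cite[Section 3]{ERS}. The space $W^{1,2}$ has an equivalent Hilbert norm.
\end{enumerate}

None of these requires $\spt\mu=X$. Indeed, almost every curve lies in $\spt\mu$, and Lipschitz functions extend from $\spt\mu$ without changing $\Lip_a$ there \cite{DGP}. Differentials of maps into $\R^m$ or $\ell^2$ are taken coordinatewise. The chain rule for $C^1$ functions of such maps follows from the uniqueness in (S2).

\section{From weak gradients to estimates at every point}\label{sec:sobolev}

This section contains the part of the proof which uses Sobolev spaces. Throughout it, compact subsets of $X$ are assumed to have finite Hausdorff dimension.

We first identify the tangent norm. As in \cite[Proposition 2.1 and Theorem 1.5]{ERS}, the inequality is proved for $\Lip_a$ and then improved by density in energy.

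\begin{lemma}\label{lem:norm}
Let $\mu$ be a measure, $(U,\varphi)$ a chart of dimension $k$, and $\mathcal Z$ a countable dense subset of an open set $V$. Then, for a.e. $x\in U\cap V$,
\[
\|v\|_x=\sup_{z\in\mathcal Z}|\ud_x\rho_z(v)|\quad\text{for all }v\in\R^k.
\]
\end{lemma}

\begin{proof}
It suffices to treat a fixed $v\in\Q^k\setminus\{0\}$. Let $\omega(x)$ denote the supremum. Since $|D\rho_z|\le1$ we have $\omega(x)\le\|v\|_x$. The map $f\mapsto\ud_xf(v)/\|v\|_x$ is linear and bounded from the $W^{1,2}$-norm to $L^2(U)$. By (S4), it takes sequences that are bounded in $W^{1,2}$ and converge in $L^2$ to $f$ to sequences converging weakly to the image of $f$.

Let $f$ be Lipschitz, let $B\subset V$ be an open ball and put $L=\LIP(f|_B)$. Enumerate $\mathcal Z\cap B=\{z_i\}$ and set $f_j=\min_{i\le j}(f(z_i)+L\rho_{z_i})$. By locality $|\ud f_j(v)|\le L\omega$. The functions $f_j$ decrease to a Lipschitz function which equals $f$ on $B$, so $|\ud f(v)|\le L\omega$ a.e. in $U\cap B$. Using a countable base of balls we get
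\[
|\ud f(v)|\le\omega\Lip_af\quad\text{a.e. in }U\cap V.
\]
Apply this to the sequence in (S1) and pass to the weak limit, to obtain $|\ud f(v)|\le\omega|Df|$. Taking $f=\xi\circ\varphi$ with $\xi$ rational gives $|\xi(v)|\le\omega(x)|\xi|_x$, and hence $\|v\|_x\le\omega(x)$.
\end{proof}

The lemma lets us pass from velocities of curves to their linear combinations.

\begin{lemma}\label{lem:linear}
Let $\mu,\eps,S,u$ be as in Definition \ref{def:curvewise}, and let $(U,\varphi)$ be a chart. Then $|\ud_xu(v)|\ge(1-\eps)\|v\|_x$ for a.e. $x\in S\cap U$ and all $v$.
\end{lemma}

\begin{proof}
For $\theta>0$ the metric $\tilde d(x,y)=\theta d(x,y)+|u(x)-u(y)|$ is bi-Lipschitz equivalent to $d$. The $\tilde d$-speed of a curve is $\theta|\gamma'_t|+|(u\circ\gamma)'_t|$. Thus the function equal to $|Df|/(1-\eps)$ on $S$ and to $|Df|/\theta$ elsewhere is a weak upper gradient of $f$ with respect to $\tilde d$. By duality, the tangent norm of $\tilde d$ is at least $(1-\eps)\|\cdot\|_x$ a.e. in $S\cap U$.

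On the other hand, the differential of $|u-u(z)|$ in the direction $v$ has absolute value at most $|\ud_xu(v)|$. This follows from the chain rule where $u\ne u(z)$, and from locality elsewhere. Lemma \ref{lem:norm} for $\tilde d$ now gives
\[
(1-\eps)\|v\|_x\le\theta\|v\|_x+|\ud_xu(v)|.
\]
Let $\theta\to0$ along a sequence.
\end{proof}

Let $\cK$ be a non-empty compact convex set of non-negative quadratic forms on $\R^m$. The \emph{excess} of a Lipschitz map $g\colon X\to\R^m$ at $x$ is the least number $e=e_\cK(g,x)\ge0$ for which there is $Q\in\cK$ with
\[
\Lip_a(\xi\cdot g)(x)^2\le Q(\xi)+e|\xi|^2\quad\text{for all }\xi\in\R^m.
\]
The excess is convex in $g$, because $\cK$ and $g\mapsto\Lip_a(\xi\cdot g)(x)^2$ are convex. It is upper semicontinuous in $x$ by \eqref{eq:dini}, and $e_\cK(g,x)\le\Lip_ag(x)^2$. If $\Lambda=\max\{Q(\xi):Q\in\cK,\ |\xi|=1\}$, then for $\delta>0$
\begin{equation}\label{eq:excess}
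e_\cK(h+r,x)\le(1+\delta)e_\cK(h,x)+\delta\Lambda+(1+\delta^{-1})\sum_{\alpha=1}^m\Lip_ar^\alpha(x)^2,
\end{equation}
where $r^\alpha$ are the coordinates of $r$. The next proposition is the main tool of the paper.

\begin{prop}\label{prop:everywhere}
Let $Z\subset X$ be compact and $f\colon X\to\R^m$ Lipschitz. Suppose that, for every probability measure $\mu$ on $Z$ and every $\delta>0$, the set $Z$ is covered up to a null set by countably many Borel sets $S$, each admitting a Lipschitz map $h\colon X\to\R^m$ with
\[
e_\cK(h,\cdot)=0\quad\text{and}\quad\max_\alpha|D(f^\alpha-h^\alpha)|\le\delta\quad\text{a.e. in }S.
\]
Then for every $\eps>0$ there is a Lipschitz map $g\colon X\to\R^m$ with
\[
|g(x)-f(x)|+e_\cK(g,x)<\eps\quad\text{for every }x\in Z.
\]
\end{prop}

\begin{proof}
Write $J_g=|g-f|+e_\cK(g,\cdot)$. We first show that
\begin{equation}\label{eq:inf}
\inf_g\int J_g\,\ud\mu=0
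\end{equation}
for every probability measure $\mu$ on $Z$.

Let $\delta\in(0,1)$. Choose disjoint compact sets $S_1,\dots,S_l$ of total measure at least $1-\delta$, with maps $h_i$ as in the hypothesis, and put $r_i=f-h_i$. Choose Lipschitz functions $\chi_i\colon X\to[0,1]$ with disjoint compact supports and with $\chi_i=1$ near $S_i$. We take the supports so small that the sets $T_i=\spt\chi_i\setminus S_i$ satisfy
\[
\sum_i\big(\LIP(f)+(1+\sqrt m)\LIP(r_i)\big)^2\mu(T_i)\le\delta.
\]
Let $r_{i,j}$ approximate $r_i$ coordinatewise as in (S1), and set
\[
g_j=f+\sum_i\chi_i(r_{i,j}-r_i).
\]
Then $g_j\to f$ in $L^2(\mu)$. Near $S_i$ we have $g_j=h_i+r_{i,j}$, so \eqref{eq:excess} gives
\[
\limsup_{j\to\infty}\int_{S_i}e_\cK(g_j,\cdot)\,\ud\mu\le(\Lambda+2m)\delta\,\mu(S_i).
\]
On $T_i$ we have
\[
\Lip_ag_j\le\LIP(f)+\LIP(r_i)+\Lip_ar_{i,j}+\LIP(\chi_i)|r_{i,j}-r_i|,
\]
so the sets $T_i$ together contribute at most $\delta$ in the limit. The remaining set has measure at most $\delta$, and $g_j=f$ near each of its points. It contributes at most $\LIP(f)^2\delta$. This proves \eqref{eq:inf}.

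Now let $\mathcal C\subset C(Z)$ consist of the continuous functions that majorize $J_g|_Z$ for some Lipschitz $g$. This set is convex. If the conclusion fails for some $\eps$, then $\mathcal C$ is disjoint from the open convex set $\{\phi:\max\phi<\eps\}$. A separating functional is bounded above on the latter set, and is therefore positive. After normalizing it we get a probability measure $\mu$ on $Z$ with $\int\phi\,\ud\mu\ge\eps$ for all $\phi\in\mathcal C$. Each $J_g|_Z$ is upper semicontinuous, and hence a decreasing limit of members of $\mathcal C$. Thus $\int J_g\,\ud\mu\ge\eps$ for all $g$, contradicting \eqref{eq:inf}.
\end{proof}

Our first application produces the following property.

\begin{defn}\label{def:ellipsoidal}
The space $X$ has the \emph{ellipsoidal approximation property} if the following holds. Let $Z\subset X$ be compact, $\eps>0$, and let $\|\cdot\|$ be a norm on some $\R^m$, with dual norm $\|\cdot\|_*$. For every $f\colon X\to(\R^m,\|\cdot\|)$ with $\LIP(f)<1$ there is a Lipschitz map $g\colon X\to\R^m$ such that $\|g-f\|<\eps$ on $Z$ and, for each $x\in Z$, some quadratic form $Q_x$ satisfies
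\begin{equation}\label{eq:ellipsoid}
\Lip_a(\xi\cdot g)(x)^2\le Q_x(\xi)\le\|\xi\|_*^2,\quad\xi\in\R^m.
\end{equation}
\end{defn}

\begin{prop}\label{prop:ellipsoidal}
If $X$ is curvewise Euclidean, then it has the ellipsoidal approximation property.
\end{prop}

\begin{proof}
Given $f$ as in Definition \ref{def:ellipsoidal}, choose $L,\eta\in(0,1)$ with $\LIP(f)\le(1-\eta)L$, and let $\cK=\{Q:0\le Q\le L^2\|\cdot\|_*^2\}$. Fix $\mu$ and $\delta$, a chart $(U,\varphi)$, and $S,u$ as in Definition \ref{def:curvewise} with parameter $\eta$. By Lemma \ref{lem:linear},
\[
\|\ud_xf(v)\|\le\LIP(f)\|v\|_x\le L|\ud_xu(v)|
\]
for a.e. $x\in S\cap U$ and all $v$. Hence $\ud_xf=A_x\circ\ud_xu$ for a linear map $A_x\colon\ell^2\to(\R^m,\|\cdot\|)$ of norm at most $L$, taken to vanish on the orthogonal complement of the image of $\ud_xu$.

Let $A$ run through a countable dense set of such linear maps, and put $h=A\circ u$. The sets $\{\max_\alpha|D(f^\alpha-h^\alpha)|\le\delta\}$ cover almost all of $S\cap U$. On $S$ we have $\Lip_a(\xi\cdot h)^2\le|A^*\xi|^2$, and the right hand side is a form in $\cK$. Thus Proposition \ref{prop:everywhere} applies. Since $L<1$, a map with small enough excess on $Z$ satisfies \eqref{eq:ellipsoid}.
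\end{proof}

The second application flattens a set of small dimension. Related perturbations, adapted to one given measure, appear in \cite{AM,Bate}. We need the estimate at all points of the set, and with Lipschitz constant close to one. Let $\sigma_1\ge\sigma_2\ge\cdots$ denote singular values.

\begin{prop}\label{prop:rank}
Let $n<m$ be integers and let $C\subset\R^m$ be compact with $\dim_HC<n+1$. For every $\eta>0$ there is a smooth map $\psi\colon\R^m\to\R^m$ such that
\[
|\psi(x)-x|<\eta,\quad\sigma_1(D\psi(x))<1+\eta,\quad\sigma_{n+1}(D\psi(x))<\eta\quad\text{for all }x\in C.
\]
\end{prop}

\begin{proof}
We use Proposition \ref{prop:everywhere} with $X=\R^m$, $Z=C$, $f=\mathrm{id}$ and
\[
\cK=\{Q:0\le Q\le|\cdot|^2,\ \operatorname{tr}Q\le n\}.
\]
For any measure on $C$ the differential $\ud_xf$ has rank at most $n$, by (S2). An orthogonal projection $\Pi$ of rank $n$ has zero excess, because $\xi\mapsto|\Pi\xi|^2$ belongs to $\cK$. The hypothesis therefore holds with $h$ running through a countable dense set of such projections.

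Given $0<\delta<1/(2m)$, we obtain a Lipschitz map $g$ with $|g-\mathrm{id}|+e_\cK(g,\cdot)<\delta$ on $C$, and hence on a neighbourhood of $C$. Almost everywhere in this neighbourhood the Jacobian matrix of $g$ satisfies
\[
\sigma_1^2\le1+\delta,\qquad\sum_i\sigma_i^2\le n+\tfrac12.
\]
Both conditions are convex. So a mollification $\psi_1$ of $g$ satisfies them on $C$, together with $|\psi_1-\mathrm{id}|<\delta$. By the inequality of arithmetic and geometric means,
\[
\|{\textstyle\bigwedge^{n+1}}D\psi_1\|=\sigma_1\cdots\sigma_{n+1}\le\vartheta:=\Big(\frac{n+1/2}{n+1}\Big)^{(n+1)/2}<1\quad\text{on }C.
\]
The set $\psi_1(C)$ again has dimension less than $n+1$, so the construction can be repeated. After $l$ steps the map $\psi=\psi_l\circ\dots\circ\psi_1$ satisfies, on $C$,
\[
|\psi-\mathrm{id}|<l\delta,\quad\sigma_1(D\psi)\le(1+\delta)^{l/2},\quad\sigma_{n+1}(D\psi)^{n+1}\le\|{\textstyle\bigwedge^{n+1}}D\psi\|\le\vartheta^l.
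\]
Choose first $l$ large and then $\delta$ small.
\end{proof}

\section{Construction of path isometries}\label{sec:construction}

Here we deduce Theorem \ref{thm:main} from the following statement.

\begin{thm}\label{thm:general}
Let $X$, $s$ and $q$ be as in Theorem \ref{thm:main}. If $X$ has the ellipsoidal approximation property, then every $F_0\colon X\to\R^q$ with $\LIP(F_0)<1$ is a uniform limit of injective path isometries.
\end{thm}

Put $n=\lfloor s\rfloor$. Besides Nash's smooth isometric embedding theorem \cite{Nash56}, we need two known facts. A \emph{polyhedron} is a finite union of compact convex polytopes in a Euclidean space.

\begin{enumerate}
\item[(P1)] If $Z$ is compact with Assouad dimension at most $s$, there is $c>0$ with the following property. For each $r>0$, the set $Z$ has a finite cover $\mathcal B_0\cup\dots\cup\mathcal B_n$ by non-empty sets of diameter at most $cr$, in which distinct members of the same $\mathcal B_i$ have distance at least $r$. This is the bound on the Nagata dimension from \cite{LDR}, in the form given by \cite[Proposition 2.5]{LS}.

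\item[(P2)] Let $P$ be a polyhedron of dimension at most $q$. Every continuous map $P\to\R^q$ which does not increase lengths is a uniform limit of maps $\iota$ that preserve distances on each simplex of some finite triangulation of $P$. This is the theorem of Krat and Akopyan \cite{Krat,Ako}, see also \cite{Pet,Min}. Such maps $\iota$ are finite-to-one and preserve the lengths of all curves.
\end{enumerate}

\begin{prop}\label{prop:polyhedron}
Let $X$ be as in Theorem \ref{thm:general}, let $Z\subset X$ be compact and $\eps>0$. Suppose $f\colon X\to(\R^m,\|\cdot\|)$ has $\LIP(f)<1$. Then there are a polyhedron $P$ of dimension at most $2n$ and continuous maps
\[
\Psi\colon Z\to P,\qquad h\colon P\to(\R^m,\|\cdot\|),
\]
neither of which increases lengths, such that $\|h\circ\Psi-f\|<\eps$ on $Z$.
\end{prop}

\begin{proof}
\emph{Step 1: factorization through $\R^M$.} Choose $a,L\in(0,1)$ with $\LIP(f)<a<L^2$. Apply Definition \ref{def:ellipsoidal} to $f/a$ and multiply the result by $a$. We get $g$ with $\|g-f\|<\eps/2$ on $Z$, and forms $Q_x\le a^2\|\cdot\|_*^2$ satisfying the first inequality in \eqref{eq:ellipsoid}. Add to $Q_x$ a small positive multiple of $|\cdot|^2$, so that the sum $Q'_x$ is at most $L^4\|\cdot\|_*^2$. By \eqref{eq:dini}, $g$ is $1$-Lipschitz near $x$ for the norm dual to $\sqrt{Q'_x}$. Multiplying these norms by $L$ and using compactness, we find open sets $V_1,\dots,V_l$ covering $Z$ and Euclidean norms $|\cdot|_{(i)}$ such that
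\[
\|\cdot\|\le L|\cdot|_{(i)}\quad\text{and}\quad|g(x)-g(y)|_{(i)}\le L\,d(x,y)\ \text{ for }x,y\in V_i.
\]

Let $\chi=(\chi_1,\dots,\chi_l)$ be a Lipschitz partition of unity on $Z$ subordinate to this cover, and let $G=(g,\chi)\colon Z\to\R^m\times\R^l$. Choose $\theta>0$ with $L_1^2:=L^2+\theta\LIP(\chi)^2<1$. In the coordinates $(b,t)\in\R^m\times\R^l$, the tensor
\[
\sum_it_i|\ud b|_{(i)}^2+\theta|\ud t|^2
\]
is a smooth Riemannian metric on an open set $\Omega\supset G(Z)$. Let $J\colon\Omega\to\R^M$ be a smooth isometric embedding with $M>n$, and put $\Phi=J\circ G$. Then $\Lip_a\Phi\le L_1$. Here and below, $\Lip_a$ is computed in $Z$.

On a tubular neighbourhood of $J(\Omega)$, let $h$ be the normal projection to $J(\Omega)$, followed by $J^{-1}$ and by $(b,t)\mapsto b$. Then $h\circ\Phi=g$, and $Dh$ has norm at most $L$ at points of $\Phi(Z)$. Fix an open set $W\supset\Phi(Z)$ on which $Dh$ has norm less than one.

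\emph{Step 2: reduction of the rank.} Let $\eta>0$, to be chosen at the end. Let $\psi$ be given by Proposition \ref{prop:rank} for $C=\Phi(Z)$, and set $\Phi_0=\psi\circ\Phi$. Then $|\Phi_0-\Phi|<\eta$ and $\Lip_a\Phi_0\le(1+\eta)L_1$. Moreover, each point of $Z$ has a neighbourhood on which $(I-\Pi)\Phi_0$ is $\eta$-Lipschitz, for some orthogonal projection $\Pi$ of rank $n$.

\emph{Step 3: projection to a polyhedron.} Take the cover in (P1) at a scale $r\le1$. For a member $E$, let $E'$ be its open $r/3$-neighbourhood in $Z$. By the Lebesgue number lemma we may choose $r$ so that each $E$ has a projection $\Pi_E$ of rank $n$ for which $(I-\Pi_E)\Phi_0$ is $\eta$-Lipschitz on $E'$. Pick $x_E\in E$ and put
\[
T_E(b)=(I-\Pi_E)(b-\Phi_0(x_E)),\qquad\chi_E=\max\{0,1-4d(\cdot,E)/r\}.
\]
Fix an orthonormal basis of $\ker\Pi_E$. For $y\in\ker\Pi_E$ and $t\ge0$, let $\tau_E(y,t)$ be obtained by truncating each coordinate of $y$ to $[-t,t]$. The map $\tau_E$ is piecewise linear, $1$-Lipschitz in $y$ and $\sqrt M$-Lipschitz in $t$. It satisfies $|\tau_E(y,t)|\le|y|$ and $\tau_E(y,0)=0$, and $\tau_E(y,t)=y$ when $|y|\le t$.

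We define maps $\Phi_1,\dots,\Phi_{n+1}$ and constants $a_i$, depending only on $i$, $c$ and $M$, such that
\begin{equation}\label{eq:induction}
|\Phi_i-\Phi_0|\le a_i\eta r,\qquad\Lip_a(\Phi_i-\Phi_0)\le a_i\eta.
\end{equation}
Start with $a_0=0$. If \eqref{eq:induction} holds for $i$, then on $E'$
\[
|T_E\circ\Phi_i|\le R_i:=(c+1+a_i)\eta r,\qquad\Lip_a(T_E\circ\Phi_i)\le(1+a_i)\eta.
\]
Set
\[
\Phi_{i+1}=\Phi_i-\sum_{E\in\mathcal B_i}\tau_E(T_E\circ\Phi_i,R_i\chi_E).
\]
The summands are supported in the disjoint sets $E'$. Hence \eqref{eq:induction} holds for $i+1$ with $a_{i+1}=a_i+(1+4\sqrt M)(c+1+a_i)$.

Let $\Psi=\Phi_{n+1}$. If $x\in E\in\mathcal B_i$, then $\Phi_{i+1}(x)=\Phi_i(x)-T_E(\Phi_i(x))$ lies in the affine $n$-plane $\{T_E=0\}$. There are at most $n$ later steps. Each of them applies one of the finitely many piecewise affine maps $(b,t)\mapsto b-\tau_{\tilde E}(T_{\tilde E}(b),t)$, where $\tilde E$ is a member of the cover, and so introduces one real parameter $t$. It follows that $\Psi(Z)$ lies in a finite union $\Sigma$ of affine subspaces of dimension at most $2n$.

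None of $a_{n+1}$, $L_1$, $W$ and $h$ depends on $\eta$. For small $\eta$ we therefore have $\Lip_a\Psi\le1$, $\Psi(Z)\subset W$ and $\|h\circ\Psi-g\|<\eps/2$. Let $P$ be the intersection of $\Sigma$ with a finite union of closed cubes in $W$ that covers $\Psi(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\mathcal S$ be the closure of $\{F\colon X\to\R^q:\LIP(F)<1\}$ under uniform convergence. It is complete for the metric $\min\{1,\sup|F-G|\}$. Fix $o\in X$ and let $Z_k=\overline B(o,k)$. Let $\mathcal U_k$ be the \emph{interior} of the set of $F\in\mathcal S$ satisfying
\[
\len(F\circ\gamma)\ge d(\gamma_0,\gamma_1)-1/k\quad\text{for all curves }\gamma\colon[0,1]\to Z_k.
\]
Let $\mathcal V_k$ be the open set of $F\in\mathcal S$ such that $F(x)\ne F(y)$ for all pairs in $\Delta_k=\{(x,y)\in Z_k\times Z_k:d(x,y)\ge1/k\}$.

A map in $\bigcap_k(\mathcal U_k\cap\mathcal V_k)$ is injective and $1$-Lipschitz, and satisfies $\len(F\circ\gamma)\ge d(\gamma_0,\gamma_1)$ for all curves.Applying this to subcurves shows that it is a path isometry. By Baire's theorem it suffices to approximate a given $F_0$ with $\LIP(F_0)<1$ by members of $\mathcal U_k$, and by members of $\mathcal V_k$.

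\emph{Density of $\mathcal U_k$.} Choose $L\in(\LIP(F_0),1)$, and then an arbitrarily small $\eps>0$, such that
\begin{equation}\label{eq:choice}
L+2\eps<1,\qquad2k(1-L^2)+4\eps<1/k.
\end{equation}
Let $\{z_1,\dots,z_l\}$ be $\eps$-dense in $Z_k$. Equip $\R^q\times\R^l$ with the norm $\max\{|a|,|b|_\infty\}$, and apply Proposition \ref{prop:polyhedron} to
\[
f=(F_0/L,\,L\rho_{z_1},\dots,L\rho_{z_l})
\]
and $Z=Z_{k+2}$. This gives $P$, $\Psi$ and $h=(h^0,h^1)$. Since $2n\le q$, (P2) provides $\iota\colon P\to\R^q$ with $|\iota-h^0|<\eps$. Then $|L\,\iota\circ\Psi-F_0|<2\eps$ on $Z$. The map $\iota\circ\Psi$ does not increase the lengths of curves in $Z$. As $X$ is a length space, $\Lip_a(\iota\circ\Psi)\le1$ on $Z_{k+1}$.

Let $\chi\colon X\to[0,1]$ be $1$-Lipschitz, equal to one on $Z_k$ and supported in $Z_{k+1}$. The map
\[
F=\chi L\,\iota\circ\Psi+(1-\chi)F_0
\]
has $\LIP(F)\le L+2\eps<1$ and $|F-F_0|<2\eps$. We claim that $F\in\mathcal U_k$.

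If not, there are $F_j\to F$ in $\mathcal S$ and curves $\gamma^j$ in $Z_k$ with
\[
\len(F_j\circ\gamma^j)<d(\gamma^j_0,\gamma^j_1)-1/k.
\]
We may assume that $\gamma^j_0\to x$ and $\gamma^j_1\to y$. After reparametrizing $\gamma^j$, we may also assume that the curves $F_j\circ\gamma^j$ are uniformly Lipschitz. Put $\alpha^j=\Psi\circ\gamma^j$, so that $L\,\iota\circ\alpha^j-F_j\circ\gamma^j\to0$ uniformly.

The curves $\alpha^j$ are equicontinuous. Otherwise there would be intervals $I_j$ with $|I_j|\to0$ such that, along a subsequence, $\alpha^j(I_j)$ converges in the Hausdorff distance to a non-degenerate continuum. The map $\iota$ would be constant on it, although $\iota$ is finite-to-one. So a subsequence of $(\alpha^j)$ converges uniformly to a curve $\alpha$ in $P$ from $\Psi(x)$ to $\Psi(y)$. By lower semicontinuity of length,
\[
L\len(\alpha)=L\len(\iota\circ\alpha)\le d(x,y)-1/k.
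\]
On the other hand $h$ does not increase lengths, and so
\[
\len(\alpha)\ge|h^1(\Psi(x))-h^1(\Psi(y))|_\infty\ge L\,d(x,y)-4\eps.
\]
Since $d(x,y)\le2k$, these two inequalities contradict \eqref{eq:choice}.

\emph{Density of $\mathcal V_k$.} Finitely many truncated distance functions give a bounded Lipschitz map $\phi\colon X\to\R^l$ with $\phi(x)\ne\phi(y)$ on $\Delta_k$. Consider $F_A=F_0+A\phi$, where $A$ is a $q\times l$ matrix. Fix $i$ and all columns of $A$ except the $i$th. For $(x,y)\in\Delta_k$ with $\phi^i(x)\ne\phi^i(y)$, the equation $F_A(x)=F_A(y)$ determines the $i$th column as a locally Lipschitz function of $(x,y)$. The range of this function is Lebesgue null, because $\dim_H\Delta_k\le2s<q$. By Fubini's theorem, $F_A\in\mathcal V_k$ for almost every sufficiently small $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:ellipsoidal} and Theorem \ref{thm:general} show that (1) implies (2). Assume (2), and apply it to $F_0=(\rho_o/2,0,\dots,0)$ for some $o\in X$. A continuous map at bounded distance from $F_0$ is proper. If it is also injective, it is a homeomorphism onto a closed set, which gives (3). Finally, a path isometry $u$ satisfies Definition \ref{def:curvewise} with $S=X$, so (3) implies (1).
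\end{proof}

\section{Spaces with curvature bounds}

In this section we verify our hypotheses under lower and upper curvature bounds. For $\RCD$-spaces we refer to \cite{AGS14,AGS15}. Their reference measure is assumed to have full support, and in the next proof gradients are taken with respect to it. The quadratic forms will be covariances of the heat kernel.

\begin{prop}\label{prop:rcd}
An $\RCD(K,N)$-space with $N<\infty$ has the ellipsoidal approximation property.
\end{prop}

\begin{proof}
We may assume $K<0$. Let $P_t$ be the heat semigroup. We use the following facts from \cite[Section 6]{AGS14} and \cite[Sections 2 and 3]{AGS15}. If $\phi$ is Lipschitz with compact support, then $\LIP(P_t\phi)\le e^{-Kt}\LIP(\phi)$, the functions $P_t\phi$ converge to $\phi$ locally uniformly as $t\to0$, and
\begin{equation}\label{eq:be}
\frac{e^{2Kt}-1}{K}|DP_t\phi|^2\le P_t(\phi^2)-(P_t\phi)^2\le\frac{1-e^{-2Kt}}{K}\LIP(\phi)^2\quad\text{a.e.}
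\end{equation}
Moreover, if a bounded continuous function majorizes $|DP_t\phi|$ almost everywhere, then it majorizes $\Lip_aP_t\phi$ everywhere.

Let $f$ and $Z$ be as in Definition \ref{def:ellipsoidal}, and fix $o\in X$. For every $\delta>0$ there is a compactly supported cut-off function, equal to one on $Z$, with $\Lip_a\le\delta/(1+\rho_o)$. Multiplying $f$ by it, with $\delta$ small, we may assume that $f$ has compact support and still $\LIP(f)<1$. Put $g=P_tf$ and
\[
Q_x(\xi)=\frac K{e^{2Kt}-1}\Big(P_t\big((\xi\cdot f)^2\big)(x)-\big(P_t(\xi\cdot f)(x)\big)^2\Big).
\]
This is a quadratic form in $\xi$, and it is bounded and continuous in $x$. By \eqref{eq:be},
\[
\Lip_a(\xi\cdot g)(x)^2\le Q_x(\xi)\le e^{-2Kt}\LIP(f)^2\|\xi\|_*^2
\]
for all $x$ and $\xi$. It remains to take $t$ small.
\end{proof}

Under an upper curvature bound we argue with curves through a point, as in \cite[Proposition 2.1]{ERS}. We recall some facts from \cite[Chapter II.3]{BH}. Let $X$ be locally $\CAT(\kappa)$. The completed tangent cone $T_xX$ is a $\CAT(0)$-space. We write $\langle a,b\rangle=|a||b|\cos\angle(a,b)$ for $a,b\in T_xX$. If $|a|=1$, then $-\langle\cdot,a\rangle$ is the Busemann function of the ray through $a$, and is thus $1$-Lipschitz. For $z$ near $x$, let $\log_xz$ be the initial velocity of the geodesic $t\mapsto z_t$, $t\in[0,1]$, from $x$ to $z$. Positive multiples of such vectors are dense in $T_xX$, and
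\begin{equation}\label{eq:cone}
d(z_t,z'_t)/t\to d(\log_xz,\log_xz')\quad\text{as }t\to0.
\end{equation}
The lines through the vertex which split off as factors of $T_xX$ form, together with the vertex, a Hilbert space factor $H_x$ \cite[Theorem II.6.15]{BH}, see also \cite{FLS}. In particular $\langle w,\cdot\rangle$ is linear on $H_x$ for each $w\in T_xX$.

Fix a small $\eps>0$. By angle comparison, every sufficiently small open ball $V$ around a given point is convex and $\CAT(\kappa)$, and $\log_y\colon V\to T_yX$ is $(1+\eps)$-Lipschitz for all $y\in V$. Put $\beta_z=-\rho_z^2/2$. By the first variation formula, the derivative of $\beta_z$ along a geodesic leaving $y$ in the direction $e$ is $\langle\log_yz,e\rangle$. Therefore
\begin{equation}\label{eq:four-point}
\LIP\big((\beta_z-\beta_{z'})|_V\big)\le(1+\eps)d(z,z'),\quad z,z'\in V.
\end{equation}
Let $\mathcal Z$ be a countable dense subset of such a ball $V$. The next lemma is a pointwise variant of the embedding of the tangent module into tangent cones in \cite{DGPS}. In the rest of the section, compact subsets of $X$ have finite Hausdorff dimension.

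\begin{lemma}\label{lem:flat}
Let $\mu$ be a measure and $(U,\varphi)$ a chart of dimension $k\ge1$. For a.e. $x\in U\cap V$ there is a linear isometric embedding $j_x\colon(\R^k,\|\cdot\|_x)\to H_x$ such that
\begin{equation}\label{eq:flat}
\ud_x\beta_z(v)=\langle\log_xz,j_xv\rangle,\quad z\in\mathcal Z,\ v\in\R^k.
\end{equation}
\end{lemma}

\begin{proof}
Weak gradients vanish on countable sets, so $\mu(U\cap\mathcal Z)=0$. We take $\ud_x\beta_z=-\rho_z(x)\ud_x\rho_z$. Call a pair $(\gamma,t)$ with $x=\gamma_t\in U\cap V$ and $|\gamma'_t|>0$ \emph{good} if
\[
(\rho_z\circ\gamma)'_t=\ud_x\rho_z((\varphi\circ\gamma)'_t)\ \text{ for }z\in\mathcal Z,\qquad\sup_{z\in\mathcal Z}\pm(\rho_z\circ\gamma)'_t=|\gamma'_t|.
\]
The second condition holds, with both signs, at a.e. $t\in\gamma^{-1}(V)$ for every absolutely continuous curve. This is because $d(y,y')=\sup_z(\rho_z(y)-\rho_z(y'))$ on $V$.

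Apply (S3) to $\xi\circ\varphi$ for rational $\xi$. For a.e. $x\in U\cap V$ we get $|\xi|_x\le\sup|\xi(v)|$, where $v$ runs over the velocities $(\varphi\circ\gamma)'_t/|\gamma'_t|$ of good pairs at $x$. These velocities form a bounded set, so the inequality extends to all $\xi$. Hence they span $\R^k$.

Fix such a point $x\notin\mathcal Z$ and a good pair at $x$, normalized so that $t=0$ and $|\gamma'_0|=1$. By \eqref{eq:four-point}, the derivative $\lambda(z)=(\beta_z\circ\gamma)'_0$ exists for every $z\in V$. The function $\rho_z-\rho_{z_t}$ attains its maximum at $x$, which gives $\lambda(z_t)=t\lambda(z)$. Now use \eqref{eq:four-point} on arbitrarily small balls around $x$, together with \eqref{eq:cone}. It follows that $\lambda=\bar\lambda\circ\log_x$ for a positively homogeneous $1$-Lipschitz function $\bar\lambda$ on $T_xX$. Since the pair is good, $\bar\lambda$ has supremum $1$ and infimum $-1$ on unit vectors.

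For fixed $z\ne x$, angle comparison gives
\[
\beta_z(y)-\beta_z(x)\le\langle\log_xz,\log_xy\rangle+o(d(x,y))\quad\text{as }y\to x.
\]
Thus the vectors $a_t=t^{-1}\log_x\gamma_t$ satisfy $|a_t|\to1$ and $\bar\lambda\le\liminf\langle\cdot,a_t\rangle$ as $t\to0^+$. Testing with unit vectors $e$ for which $\bar\lambda(e)$ is close to one, we see that $a_t$ converges to a unit vector $a$, with
\[
\bar\lambda\le\langle\cdot,a\rangle,\qquad\bar\lambda(a)=1.
\]
The reversed curve likewise gives a unit vector $b$ with $-\bar\lambda\le\langle\cdot,b\rangle$ and $\bar\lambda(b)=-1$. As $\bar\lambda$ is $1$-Lipschitz, $\angle(a,b)=\pi$. The triangle inequality for angles then gives $\langle\cdot,a\rangle+\langle\cdot,b\rangle\le0$, and so
\[
\bar\lambda=\langle\cdot,a\rangle=-\langle\cdot,b\rangle.
\]
The two Busemann functions of the line through $b$ and $a$ thus sum to zero. Consequently the two asymptotic rays from any point form a parallel line, and $T_xX$ splits off this line \cite[Theorem II.2.14]{BH}. Hence $a\in H_x$.

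Define $j_x$ by $v\mapsto a$ on a basis consisting of velocities of good pairs. Then \eqref{eq:flat} holds by linearity. By Lemma \ref{lem:norm},
\[
\|v\|_x=\sup_{z\in\mathcal Z}\frac{|\langle\log_xz,j_xv\rangle|}{|\log_xz|}=|j_xv|.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:cat}
A proper, locally $\CAT(\kappa)$ space whose compact subsets have finite Hausdorff dimension is curvewise Euclidean.
\end{prop}

\begin{proof}
Fix $\mu$, a chart $(U,\varphi)$ of dimension $k$, and $\eps,V,\mathcal Z$ as above. For almost every curve and a.e. $t\in\gamma^{-1}(U\cap V)$ we have
\begin{equation}\label{eq:speed}
|\gamma'_t|=\sup_{z\in\mathcal Z}|(\rho_z\circ\gamma)'_t|\le\|(\varphi\circ\gamma)'_t\|_{\gamma_t}.
\end{equation}
If $k=0$ we can therefore take $u=0$ on $U\cap V$. Suppose $k\ge1$, and let $\mathcal F$ be the countable family of finite sums $\sum\beta_zc_z$ with $z\in\mathcal Z$ and $c_z\in\Q^k$. We claim that for each $x$ as in Lemma \ref{lem:flat}, some $u\in\mathcal F$ satisfies
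\begin{equation}\label{eq:claim}
\LIP(u|_V)\le(1+\eps)^4,\qquad|\ud_xu(v)|\ge(1-3\eps)\|v\|_x\ \text{ for all }v.
\end{equation}
This proves the proposition. Indeed, each $u\in\mathcal F$ satisfying the first inequality determines a Borel set $S\subset U\cap V$ on which the second holds, and these sets cover almost all of $U\cap V$. By \eqref{eq:speed}, a Lipschitz extension of $(1+\eps)^{-4}u|_V$ is as required in Definition \ref{def:curvewise}, with a parameter that tends to zero with $\eps$.

To prove the claim, use $j_x$ and an orthonormal basis to identify $(\R^k,\|\cdot\|_x)$ with a Euclidean subspace $\R^k\subset H_x$. The mean of the gradient of a Lipschitz function $\phi$ over the unit ball of $\R^k$ is $k\int\phi(w)w\,\ud\sigma(w)$, where $\sigma$ is the uniform probability measure on the unit sphere. Partition the sphere into finitely many Borel sets $\Omega_i$ of diameter at most $\eps/k$. Pick $w_i\in\Omega_i$ and put $c_i=k\int_{\Omega_i}w\,\ud\sigma$. Then $\sum_i\phi(w_i)c_i$ differs from this mean by at most $\eps\LIP(\phi)$. By McShane's extension theorem we obtain
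\begin{equation}\label{eq:average}
\Big|\sum_i\phi(w_i)c_i\Big|\le(1+\eps)\LIP(\phi),\qquad\Big|\sum_i\langle w_i,v\rangle c_i-v\Big|\le\eps|v|
\end{equation}
for every function $\phi$ on the finite set $\{w_i\}$ and every $v\in\R^k$.

By \eqref{eq:cone} we can find $r>0$ and points $z^i\in\mathcal Z$ such that $r^{-1}\log_xz^i$ is as close to $w_i$ as we wish, and $d(z^i,z^l)\le(1+\eps)r|w_i-w_l|$. Let
\[
u=r^{-1}\sum_i\beta_{z^i}c_i.
\]
For $y,y'\in V$, the function $\phi(w_i)=(\beta_{z^i}(y)-\beta_{z^i}(y'))/r$ has $\LIP(\phi)\le(1+\eps)^2d(y,y')$ by \eqref{eq:four-point}. The first estimate in \eqref{eq:average} gives $\LIP(u|_V)\le(1+\eps)^3$. The second one and \eqref{eq:flat} give $|\ud_xu(v)-v|\le2\eps|v|$, once $r^{-1}\log_xz^i$ is close enough to $w_i$. Replacing the vectors $c_i/r$ by nearby rational ones yields \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curvature}]
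An $\RCD(K,N)$-space is a proper length space, and its compact subsets have Assouad dimension at most $N$ by the Bishop--Gromov inequality \cite{Stu}. Proposition \ref{prop:rcd} and Theorem \ref{thm:general} give condition (2), so (a) follows from Theorem \ref{thm:main}. The spaces in (b) are $\RCD(K,n)$-spaces for a suitable $K$ and a suitable measure. For Alexandrov spaces this is proved in \cite{Pet2,ZZ,KMS}, and for Ricci limits it follows from the stability of the $\RCD$-condition. Case (c) follows from Proposition \ref{prop:cat} and Theorem \ref{thm:main}.
\end{proof}

\section{A space without maps of bounded length distortion}

It remains to prove Theorem \ref{thm:bld}. The construction adapts the diamond argument used by Laakso \cite{Laa} and Lang--Plaut \cite{LP} to rule out bi-Lipschitz embeddings. That argument needs a lower bound for the distance between the images of opposite corners, which \eqref{eq:bld} does not provide. We therefore fill in each diamond, so that the lower bound is needed only for a derivative, and attach the next generation densely inside it.

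\begin{proof}[Proof of Theorem \ref{thm:bld}]
Let $R_0=[0,\frac12]^2$ with the $\ell^1$-metric. Its \emph{poles} are $p_-=(0,0)$ and $p_+=(\frac12,\frac12)$, and their distance is $\diam R_0=1$. Enumerate as $I_1,I_2,\dots$ the horizontal and vertical segments which cross $R_0$ at a rational coordinate. Divide $I_j$ into $2^j$ segments of length $2^{-j-1}$, and call these \emph{marked}. Each marked segment has length at most $1/4$, and the squares of their lengths sum to $1/4$.

Let $X_0=R_0$, the only square of generation $0$. To obtain $X_{k+1}$ from $X_k$, consider each marked segment of each square of generation $k$. Glue to its two endpoints the poles of a new copy of $R_0$, scaled so that its diameter is the length of the segment. The new copies are the squares of generation $k+1$. The gluing creates no shortcuts, so $X_k$ and all the squares embed isometrically in the length space $X_{k+1}$. Let $X$ be the completion of $\bigcup_kX_k$.

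The squares $R$ of generation $k$ satisfy $\sum(\diam R)^2=4^{-k}$. In particular their diameters tend to zero, and by induction each $X_k$ is compact. Let $\widehat R$ be the closure of the union of $R$ and its descendants, so that $\diam\widehat R\le2\diam R$. For $k\ge1$, the union of $X_{k-1}$ and the sets $\widehat R$ of generation $k$ is closed and dense, and hence equals $X$. It follows that $X$ is a compact length space, and thus geodesic. It also follows that $\mathcal H^2(X\setminus\bigcup_kX_k)=0$. Therefore $0<\mathcal H^2(X)<\infty$.

Suppose a map $F$ from $X$ to a Hilbert space satisfies \eqref{eq:bld} for rectifiable curves. After scaling, $F$ is $1$-Lipschitz and $\len(F\circ\gamma)\ge c\len(\gamma)$ for some $c>0$. Put
\[
L=\sup_R\frac{|F(p_+(R))-F(p_-(R))|}{\diam R}\le1,
\]
where $R$ runs over all squares and $p_\pm(R)$ are its poles.

Fix a square and identify it with $R_0$, scaling the target by the same factor. The endpoints of each marked segment are poles of a square, so $F$ stretches their distance by a factor at most $L$. Every horizontal or vertical segment is a limit of unions of consecutive marked segments. Hence $|\partial_1F|\le L$ and $|\partial_2F|\le L$ almost everywhere. The lower length bound on segments of direction $(1,-1)$ gives $|\partial_1F-\partial_2F|\ge2c$ almost everywhere. By the parallelogram law,
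\[
|\partial_1F+\partial_2F|^2\le4(L^2-c^2)\quad\text{a.e.}
\]
Integrating along almost every segment of direction $(1,1)$, and using the continuity of $F$, we get $|F(p_+)-F(p_-)|^2\le L^2-c^2$. The square was arbitrary, so $L^2\le L^2-c^2$, a contradiction.
\end{proof}

\end{document}
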